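\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}\nc{\pa}{\partial}
\nc{\al}{\alpha}\nc{\la}{\lambda}\nc{\La}{\Lambda}\nc{\ve}{\varepsilon}
\nc{\G}{{\mathfrak g}}\nc{\HH}{{\mathfrak h}}\nc{\N}{{\mathfrak n}}
\nc{\SL}{{\mathfrak{sl}}}
\nc{\CC}{{\mathbb C}}\nc{\ZZ}{{\mathbb Z}}
\nc{\VV}{{\mathbb V}}\nc{\FF}{{\mathbb F}}\nc{\MM}{{\mathbb M}}
\nc{\cB}{{\mathcal B}}\nc{\cC}{{\mathcal C}}\nc{\cH}{{\mathcal H}}
\nc{\cM}{{\mathcal M}}\nc{\cO}{{\mathcal O}}\nc{\cP}{{\mathcal P}}
\nc{\cU}{{\mathcal U}}\nc{\cY}{{\mathcal Y}}\nc{\cI}{{\mathcal I}}
\nc{\sP}{{\mathsf P}}\nc{\sQ}{{\mathsf Q}}
\nc{\vac}{{\mathbf 1}}\nc{\ee}{{\mathbf e}}
\nc{\res}{\on{res}}\nc{\Imm}{\on{Im}}

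\begin{document}

\title[Solutions and unitarity of the KZB equations]
{Integral solutions and unitarity of the KZB equations in arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsection*{Introduction}

Let $\G$ be a simple Lie algebra. The conformal blocks of integrable level $k$ modules over its affine algebra form a vector bundle $\cB$ on the moduli space of pointed curves of genus $g$. The Knizhnik-Zamolodchikov-Bernard (KZB) equations define a projectively flat connection on $\cB$ (\cite{TUY}). In \cite{EF}, Enriquez and Felder obtained solutions of these equations in genus $>1$ as integrals over twisted cycles. Their formulas are restricted to $\SL_2$ and take values in a sheaf of infinite rank. They do not determine which of these solutions come from $\cB$, nor whether all flat sections of $\cB$ have an integral expression.

We prove two results, valid for every $\G$, every integer $k\geq1$, every genus and all weights. The first is an integral formula which gives \emph{all} solutions of the KZB equations. The second is a convergent integral formula for the invariant scalar product of conformal blocks.

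\subsubsection*{Integral formulas}

To a conformal block $\psi$ on a curve $X$ we attach finitely many holomorphic $N$-forms $\Omega_p(\psi)$ on a finite cover $Y$ of a configuration space $U\subset X^N$. They are the coefficients of an expansion
$$
F_\psi=M\sum_p\theta_p(Z)\,\Omega_p(\psi).
$$
Here $F_\psi$ is a correlation function of nilpotent currents in the product of $\psi$ with a system of free fermions, $M$ is a product of prime forms, and the $\theta_p$ are theta-functions of level $k+h^\vee$.

The main result, Thm.\ \ref{thm:main}, says that $\psi\mapsto([\Omega_p(\psi)])_p$ is injective and carries the KZB connection to the Gauss-Manin connection of $H^N(Y)$. Hence the periods $\sum_p\int_{C_p}\Omega_p$ are exactly the flat sections of the bundle of coinvariants $\cB^*$. Those of $\cB$ follow by duality.

\subsubsection*{The scalar product}

The forms $\Omega_p(\psi)$ are square-integrable (Prop.\ \ref{prop:L2}), and
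$$
\psi\mapsto\int_U\sum_p|\Omega_p(\psi)|^2
$$
is a positive definite form preserved by the connection. In sect.\ \ref{sect:scalar} we show that it is modular invariant up to a factor and compatible with the fusion of marked points. We deduce that it is a multiple of the scalar product of the Reshetikhin-Turaev theory (Thm.\ \ref{thm:tqft}). We also find that $\on{End}(\cB)$ is of geometric origin (Cor.\ \ref{cor:geom}).

\subsubsection*{The role of the fermions}

After the fermions are added, the $N=2$ superconformal algebra of Kazama and Suzuki acts on each module (\cite{KS,HT}). One of its relations expresses the stress tensor, minus its Cartan part, as a bracket $[Q_0,G(z)]$. This gives flatness, by the descent argument of topological field theory (\cite{DVV}). The zero mode of the same relation is a Laplacian, whose positivity gives square-integrability.

\subsubsection*{Earlier work}

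Integral solutions are due to Schechtman and Varchenko in genus $0$ (\cite{SV}), and to Felder-Varchenko and Kuroki-Takebe in genus $1$ (\cite{FV,KT}). The description of blocks by nilpotent currents goes back to Feigin and Stoyanovsky (\cite{FS}); its twisted form is the basis of \cite{EF}.

Gaw\c edzki derived from the functional integral a formula for the scalar product for $\SL_2$ in genus $>1$, and asked for a proof that it converges and is invariant (\cite{Ga}). In genus $1$, invariance was proved in \cite{FG} assuming convergence. The problem of writing down an invariant scalar product in general is also raised in \cite{BL}. In genus $0$ it was solved by Ramadas for $\SL_2$ and by Belkale for all $\G$ (\cite{R,Be}), and we follow them in deducing unitarity from square-integrability by Hodge theory. A different construction for $\SL_2$ is given in \cite{A}.

On the topological side, Bezrukavnikov, Finkelberg and Schechtman used quantum groups to realize the local systems of conformal blocks in any genus as subquotients of intersection cohomology of configuration spaces (\cite{BFS}). The monodromy of our forms is of the same type as their Heisenberg local system. Hodge structures on modular functors were constructed abstractly in \cite{Go}.

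Our formula answers Gaw\c edzki's problem with an integral which differs from his, and we make no claim about his particular integral. Unlike \cite{EF}, we treat only integrable modules.

\section{Fermions and harmonic vectors}

\begin{notation}
We write $\G=\N_-\oplus\HH\oplus\N_+$, and identify $\HH$ with $\HH^*$ by the invariant form for which long roots have square length $2$. The weight, root and coroot lattices are $\sP\supset\sQ\supset\sQ^\vee$. We denote by $\rho$ the half-sum of the positive roots and by $h^\vee$ the dual Coxeter number, so that $\sum_{\al>0}(\al,h)\al=h^\vee h$. We set $\kappa=k+h^\vee$ and $\Gamma=\kappa\sQ^\vee$.

We choose root vectors $e_\al,f_\al$ ($\al>0$), exchanged by the compact anti-involution, such that $(e_\al,f_\al)=1$ and $[e_\al,e_\beta]=C_{\al\beta}e_{\al+\beta}$ with $C_{\al\beta}$ real. All brackets are graded. The word \emph{weight} refers to $\HH$ and the word \emph{degree} to $L_0$.
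\end{notation}

\subsection{The Kazama-Suzuki operators}

For $\La$ dominant of level $\leq k$, let $\VV_\La$ be the irreducible integrable module of level $k$ whose component of least degree is the $\G$-module of \emph{lowest} weight $-\La$. Let $v_\La$ be its vector of that weight. Let $\FF$ be the Fock space of the odd fields
$$
c_\al(z)=\sum_n c_{\al,n}z^{-n},\qquad b_\al(z)=\sum_n b_{\al,n}z^{-n-1}\qquad(\al>0),
$$
whose only nonzero brackets are $[c_{\al,n},b_{\al,-n}]=1$. Its vacuum $\vac$ is killed by $c_{\al,n}$ for $n>0$ and by $b_{\al,n}$ for $n\geq0$.

Set $\MM_\La=\VV_\La\otimes\FF$. This is a module over the vertex superalgebra $\MM_0$. It has a positive definite Hermitian form such that $e_{\al,n}^*=f_{\al,-n}$ and $c_{\al,n}^*=b_{\al,-n}$. We use the same letter for a vector of $\MM_0$ and for its field. For $h\in\HH$, and $(h^i)$ a real orthonormal basis of $\HH$, set
\begin{gather*}
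\hat h=h+\sum_{\al}(\al,h):\!c_\al b_\al\!:,\qquad
\hat e_\al=e_\al+\sum_\beta C_{\al\beta}c_{\al+\beta}b_\beta,\\
Q=\sum_\al f_\al c_\al+\frac12\sum_{\al,\beta}C_{\al\beta}c_\al c_\beta b_{\al+\beta},\qquad
G=\sum_\al e_\al b_\al-\frac12\sum_{\al,\beta}C_{\al\beta}b_\al b_\beta c_{\al+\beta},\\
T=T_{\rm Sugawara}+\sum_\al:\!\pa c_\al\,b_\al\!:,\qquad
T^\HH=\frac1{2\kappa}\sum_i:\!\hat h^i\hat h^i\!:+\frac1\kappa\pa\hat\rho,
\end{gather*}
and $T'=T-T^\HH$. The modes of $T,T^\HH,T'$ are $L_n,L_n^\HH,L'_n$. We write $Q(z)=\sum Q_nz^{-n-1}$ and $G(z)=\sum G_nz^{-n-2}$, so that $Q_0^*=G_0$.

The $\hat h$ form a Heisenberg algebra of level $\kappa$. The fields $\hat e_\al$ and $Q$ are primary of degree $1$ for $T$. The modes of the $\hat e_\al$ give the tensor product of two actions of $\N_+((t))$, on $\VV_\La$ and on $\FF$.

We use the following result of \cite{KS} (see also \cite{HT,Ge}), valid for $k\geq0$: \emph{the fields $Q$ and $G$ commute with the $\hat h$, and}
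\begin{equation}\label{KS}
[G(z),G(w)]=0,\qquad[Q_0,G(z)]=\kappa T'(z).
\end{equation}
In the language of those papers, $Q$ and $G$ are multiples of the two supercurrents of the coset $\G/\HH$, and $T'$ is its topologically twisted stress tensor. The definition of $G$ and the relation $G_n^2=0$ give
\begin{equation}\label{descent}
[G_n,c_\al(z)]=z^{n+1}\hat e_\al(z),\qquad[G_n,\hat e_\al(z)]=0.
\end{equation}

\subsection{Harmonic vectors}

Set $\Delta(\mu)=(\mu,\mu-2\rho)/2\kappa$. A vector $u\in\MM_\La$ of weight $\mu$ is called \emph{$\HH$-primary} if $\hat h_nu=0$ for all $n>0$, and \emph{harmonic} if $L_0u=\Delta(\mu)u$.

\begin{lemma}\label{lem:laplace}
In weight $\mu$ we have $L_0\geq\Delta(\mu)$. A vector is harmonic iff it is $\HH$-primary and killed by $Q_0$ and $G_0$. On the image of $G_0$ we have $L_0>\Delta(\mu)$.
\end{lemma}

{\em Proof.} By (\ref{KS}),
$$
\kappa(L_0-\Delta(\mu))=Q_0^*Q_0+G_0^*G_0+\sum_i\sum_{n>0}(\hat h^i_n)^*\hat h^i_n .
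$$
This gives the first two statements. The third follows because the image of $G_0$ is orthogonal to the kernel of $Q_0$. \hfill\qed\medskip

In particular, harmonic vectors are killed by $L_n$ for $n>0$. The vectors $v_\La\otimes\vac$ are harmonic. So is $c_\beta$ for $\beta$ simple, since $\Delta(\beta)=0$. As $\hat e_\beta=G_{-1}c_\beta$, we get
\begin{equation}\label{Qe}
Q_0\hat e_\beta=\kappa L'_{-1}c_\beta\qquad(\beta\text{ simple}).
\end{equation}

For $\gamma\in\sQ^\vee$, let $\ve'_\gamma\in\VV_0$ and $\ve''_\gamma\in\FF$ be the translates of the vacua by $\gamma$. They are killed by $h_n$ for $n>0$, and by
\begin{equation}\label{annih}
e_{\al,n}\ \ (n\geq(\al,\gamma)),\qquad c_{\al,n}\ \ (n>(\al,\gamma)),\qquad
f_{\al,n},\,b_{\al,n}\ \ (n\geq-(\al,\gamma)).
\end{equation}
Their weights are $-k\gamma$ and $-h^\vee\gamma$. Their degrees are $k(\gamma,\gamma)/2$ and $h^\vee(\gamma,\gamma)/2+(\rho,\gamma)$. Thus $\ve_\gamma=\ve'_\gamma\otimes\ve''_\gamma$ is harmonic of weight $-\kappa\gamma$. It is even, since its fermion number is $-2(\rho,\gamma)$.

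\begin{lemma}\label{lem:lattice}
We have $L'_{-1}\ve_\gamma=0$ and $L_{-1}\ve'_\gamma=-\gamma_{-1}\ve'_\gamma$. If $u\in\MM_\La$ is $\HH$-primary of weight $\mu$, then $\ve_\gamma(z)u\in z^{-(\gamma,\mu)}\MM_\La[[z]]$.
\end{lemma}

{\em Proof.} Every term of $G_{-1}$ contains one of the operators (\ref{annih}). So $G_{-1}$ and $Q_0$ both kill $\ve_\gamma$, and $L'_{-1}\ve_\gamma=0$. Therefore $L_{-1}\ve_\gamma=L^\HH_{-1}\ve_\gamma=-\hat\gamma_{-1}\ve_\gamma$. The component of this identity in $\VV_0\otimes\ve''_\gamma$ is the second statement. The identity also gives
$$
\pa_z\ve_\gamma(z)u=-\Big(\frac{(\gamma,\mu)}z+\sum_{n>0}\hat\gamma_{-n}z^{n-1}\Big)\ve_\gamma(z)u,
$$
which determines the leading exponent. \hfill\qed\medskip

\subsection{Products of nilpotent currents}

The next Lemma is the source of all our convergence statements.

\begin{lemma}\label{lem:gap}
Let $\beta_1,\ldots,\beta_s$ be simple roots. Let $u'$ be a nonzero coefficient of $\hat e_{\beta_1}(z_1)\cdots\hat e_{\beta_s}(z_s)u$, of weight $\mu$.

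1) If $u$ is harmonic and $s\geq1$, then $\deg u'>\Delta(\mu)$.

2) If $u$ is the vacuum and $s\geq2$, then $\deg u'>\Delta(\mu)+1$.
\end{lemma}

{\em Proof.} Since $G_0u=0$, (\ref{descent}) gives
$$
G_0\,c_{\beta_1}(z_1)\hat e_{\beta_2}(z_2)\cdots\hat e_{\beta_s}(z_s)u=z_1\,\hat e_{\beta_1}(z_1)\cdots\hat e_{\beta_s}(z_s)u.
$$
So $u'$ is in the image of $G_0$, and Lemma \ref{lem:laplace} gives 1). The vacuum is also killed by $G_{-1}$, so in case 2)
$$
G_{-1}G_0\,c_{\beta_1}(z_1)c_{\beta_2}(z_2)\hat e_{\beta_3}(z_3)\cdots\hat e_{\beta_s}(z_s)u=(z_1-z_2)\,\hat e_{\beta_1}(z_1)\cdots\hat e_{\beta_s}(z_s)u.
$$
We may divide by $z_1-z_2$ in $\MM_0((z_1))\cdots((z_s))$. Thus $u'$ is in the image of $G_{-1}G_0$, and $G_{-1}$ raises the degree by $1$. \hfill\qed\medskip

\begin{lemma}\label{lem:unique}
Let $\FF_+=U(\N_+((t)))\vac\subset\FF$. The harmonic vectors of $\VV_\La\otimes\FF_+$ are the multiples of $v_\La\otimes\vac$.
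\end{lemma}

{\em Proof.} Let $Q^\FF,G^\FF$ be the cubic parts of $Q,G$; they are the operators of level $0$. By the previous proof, the vectors of $\FF_+$ of nonzero weight lie in the image of $G_0^\FF$.

Being harmonic is a condition on weight and degree only. So it is enough to consider a harmonic $v\otimes w$, with $v$ and $w$ homogeneous for both gradings. The terms $v\otimes Q_0^\FF w$ and $f_{\al,n}v\otimes c_{\al,-n}w$ of $Q_0(v\otimes w)$ have first factors in different homogeneous components, so each vanishes. From $Q_0^\FF w=0$ we get $w\in\CC\vac$. Then $f_{\al,n}v=0$ for $n\geq0$. In the same way, $G_0(v\otimes w)=0$ gives $e_{\al,n}v=0$ for $n>0$. So $v\in\CC v_\La$. \hfill\qed\medskip

\section{Correlation functions}

\subsection{Conformal blocks and the KZB connection}\label{sect:blocks}

Let $X$ be a compact connected curve of genus $g$, with distinct points $P_1,\ldots,P_n$ ($n\geq1$) and coordinates $t_i$ at these points. The space $\cB$ consists of the linear forms on $\otimes_i\VV_{\La_i}$ which are invariant under the $\G$-valued meromorphic functions with poles at the $P_i$.

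Up to a scalar, there is one nonzero form $\phi$ on $\FF^{\otimes n}$ invariant under the operators $\sum_i\res_{P_i}(b_\al f)$ and $\sum_i\res_{P_i}(c_\al\omega)$, where $f$ and $\omega$ are functions and one-forms with poles at the $P_i$. For $\psi\in\cB$, the form $\Psi=\psi\otimes\phi$ is a conformal block of $\MM_0$. The following standard facts hold for each of $\psi,\phi,\Psi$ (\cite{TUY,KNTY,FB}).

\medskip
(a) \emph{Propagation.} A block extends uniquely when further points, carrying the vacuum module, are added. We write $\langle u\rangle$ for the value of the extension of $\Psi$ on a tensor $u=\otimes u_j$ placed at points $w_j$. It is meromorphic in the added points, with poles only where points collide. Its expansion as some added points approach $w_j$ is obtained by applying their fields to $u_j$. When an added point moves in a chart, $\pa_{w_j}\langle u\rangle=\langle L_{-1}^{(j)}u\rangle$.

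(b) \emph{Changes of coordinate.} A vector of degree $\delta$ which is primary for $T$ gives a $\delta$-differential. The current $\hat h$ obeys
\begin{equation}\label{anomaly}
\hat h(t)dt=\hat h(\tilde t)d\tilde t-(\rho,h)\,d\ln(d\tilde t/dt).
\end{equation}

(c) \emph{Deformations.} Let all data depend holomorphically on a point of a polydisc $S$. Lift a coordinate vector field $\pa$ of $S$ to a vector field $\tilde\pa$ on the family of curves, with poles only along the $P_i$. Write $\tilde\pa=\pa+\xi_j\,\pa/\pa t_j$ near $w_j$, and set
$$
(D\Psi)(u)=\pa(\Psi(u))+\Psi(T[\xi]u),\qquad T[\xi]=\sum_j\res(\xi_jT(t_j)dt_j)^{(j)}.
$$
Then $D$ preserves conformal blocks and commutes with propagation.

\medskip
The operators $D$ on $\cB$, taken modulo scalar functions, form the projective KZB connection. A connection of the form $\nabla_\pa=D+(\text{a function on }S)$ will be called a \emph{representative} of it. Since $\phi$ is unique up to a scalar, $D(\psi\otimes\phi)=(D\psi+f\psi)\otimes\phi$, where the function $f$ is independent of $\psi$.

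By (\ref{anomaly}), $\hat h(t)dt+(\rho,h)\,d\ln(\eta/dt)$ is a one-form for any nonzero meromorphic one-form $\eta$. The residue theorem then shows that $\langle u\rangle=0$ unless the total weight of $u$ is $(2-2g)\rho$. Applied to $Q(t)dt$, it gives
\begin{equation}\label{Qward}
\langle Q_0u\rangle=0,
\end{equation}
where $Q_0$ acts on tensors as an odd derivation.

\subsection{The function $F_\psi$}

We assume that $\sum_i\La_i\in\sQ$, since otherwise $\cB=0$. Write
$$
d=g\sum_{\al>0}\al^\vee=\gamma_1+\cdots+\gamma_r
$$
as a sum of simple coroots. Each of them occurs at least $g$ times, and $(\al,d)\geq2g$ for all $\al>0$. Let $\nu_1,\ldots,\nu_m$ be a list of positive roots in which $\al$ occurs $(\al,d)+1-g$ times. For each $j$, choose a simple root $\delta_j$ such that $e_{\nu_j}\in\on{ad}(U\N_+)e_{\delta_j}$. Define $N$ and simple roots $\beta_1,\ldots,\beta_N$ by
$$
\beta_1+\cdots+\beta_N=\sum_i\La_i+kd+\sum_j(\nu_j-\delta_j).
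$$
We place vectors at distinct points of $X$ as follows:
$$
\begin{array}{c|cccc}
\text{point}&P_i&x_j&y_l&z_j\\ \hline
\text{vector}&v_{\La_i}\otimes\vac&c_{\delta_j}&\ve_{\gamma_l}&\hat e_{\beta_j}\\
\text{weight}&-\La_i&\delta_j&-\kappa\gamma_l&\beta_j
\end{array}
$$
The $P_i$ and $x_j$ are called the \emph{fixed points}. We denote the list of all the points by $(w_j)$ and their weights by $(\mu_j)$. Since $\sum\nu_j=h^\vee d+(2-2g)\rho$, we have
\begin{equation}\label{neutral}
\sum_j\mu_j=(2-2g)\rho.
\end{equation}
Let $u_0$ be the tensor product of these vectors, and set $F_\psi(y,z)=\langle u_0\rangle$.

\begin{prop}\label{prop:inj}
If the points $x_j$ are generic, $\psi\mapsto F_\psi$ is injective.
\end{prop}

{\em Proof.} The divisor $D_\al=\sum_l(\al,\gamma_l)y_l$ has degree $>2g-2$, so $H^1(\cO(D_\al))=0$. Choose $y$ such that $\sum_{\gamma_l=\gamma}y_l$ is nonspecial for each simple coroot $\gamma$. For generic $x$, the divisors $D'_\al=D_\al-\sum_{\nu_j=\al}x_j$ have $H^0=H^1=0$. These conditions remain true for nearby $y$.

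Consider first the fermions. Let $\mathbf w$ be the tensor with $\vac$ at $P_i$, $c_{\nu_j}$ at $x_j$ and $\ve''_{\gamma_l}$ at $y_l$. By (\ref{annih}), it is killed by $\res(b_\al f)$ and $\res(c_\al\omega)$ for local sections $f$ of $\cO(D'_\al)$ and $\omega$ of $\Omega^1_X(-D'_\al)$. Both bundles have $H^1=0$. So every fermion mode is the sum of an operator under which $\phi$ is invariant and an operator killing $\mathbf w$. As $\mathbf w$ generates the Fock space and $\phi\neq0$, it follows that $\phi(\mathbf w)\neq0$.

Assume now that $F_\psi=0$. Let $\mathfrak N$ be the direct sum of the algebras $\N_+((t))$ at the fixed points. Let $\mathbf v\otimes\mathbf w_0$ be the part of $u_0$ placed at the $P_i,x_j,y_l$, with $\mathbf w_0$ the fermionic factor. Its correlation function with any product of simple root currents $\hat e_\beta$ vanishes: this function is either $F_\psi$, or has the wrong total weight. Expanding at the fixed points, we get $\Psi(a(\mathbf v\otimes\mathbf w_0))=0$ for all $a\in U\mathfrak N$.

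In other words, the linear forms $a\mapsto\psi(a\mathbf v)$ and $a\mapsto\phi(a\mathbf w_0)$ have product zero in the algebra $(U\mathfrak N)^*$. By the Poincar\'e-Birkhoff-Witt (PBW) theorem this is a ring of formal power series, hence a domain. The second form is nonzero, since $\mathbf w\in U\mathfrak N\cdot\mathbf w_0$. So
\begin{equation}\label{vanish}
\psi(a\mathbf v)=0\qquad\text{for all }a\in U\mathfrak N\text{ and all nearby }y.
\end{equation}

We now forget the $x_j$, where $\mathbf v$ is the vacuum. The affine algebra attached to the points $P_i,y_l$ is the sum of four subspaces: the global functions; $\N_+((t_1))$; the span of the $(\gamma_l)_{-1}$ placed at $y_l$; and the stabilizer of the line $\CC\mathbf v$. For the $\N_-$-part this follows from $H^1(\cO(D_\al))=0$ and (\ref{annih}). For the $\HH$-part it follows from nonspeciality, and for the $\N_+$-part from the fact that $X-\{P_1\}$ is affine.

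Let $U_s$ be the PBW filtration of the enveloping algebra of this affine algebra, and assume that $\psi$ vanishes on $U_{s-1}\mathbf v$. Modulo $U_{s-1}\mathbf v$ and the image of the global functions, $U_s\mathbf v$ is spanned by vectors $a\prod_l(\gamma_l)_{-1}^{s_l}\mathbf v$, where $a\in U(\N_+((t_1)))$ has order $s-\sum s_l$. By Lemma \ref{lem:lattice}, such a vector is congruent to $\pm a\prod_l(L_{-1}^{(y_l)})^{s_l}\mathbf v$ modulo $U_{s-1}\mathbf v$. The value of $\psi$ on the latter is a derivative of (\ref{vanish}) in $y$, hence is zero. By induction on $s$, $\psi=0$. \hfill\qed\medskip

\section{Expansion in theta-functions}

\subsection{The master function}

Fix a canonical basis $(A_a,B_a)$ of $H_1(X,\ZZ)$. Let $\omega_a$ be the holomorphic differentials with $\int_{A_a}\omega_b=\delta_{ab}$, and let $\tau$ be the period matrix. The prime form $E(t,t')$ is a $(-\frac12,-\frac12)$-form on the universal cover, with simple zeroes over the diagonal and no other zeroes (\cite{Fay}). When $t$ goes around $A_a$, resp.\ $B_a$, it is multiplied by $\pm1$, resp.\ $\pm\exp(-i\pi\tau_{aa}-2i\pi\int_{t'}^t\omega_a)$.

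Choose a nonzero meromorphic one-form $\eta$, with divisor $\sum m_iR_i$, and lifts of all points to the universal cover. Then $\varsigma(t)=\eta(t)\prod_iE(t,R_i)^{-m_i}$ is a $g$-form without zeroes or poles. Set
$$
M=\prod_{j<l}E(w_j,w_l)^{(\mu_j,\mu_l)/\kappa}\prod_j\varsigma(w_j)^{-(\rho,\mu_j)/\kappa},
$$
and define $Z\in\HH^g$ by
$$
Z_a=\sum_j\mu_j\int^{w_j}\omega_a+\rho\sum_im_i\int^{R_i}\omega_a .
$$
By (\ref{neutral}), $Z$ needs no base point, and $M$ is a $\Delta(\mu_j)$-differential in $w_j$. When a set $I$ of points collides, $M$ has order
\begin{equation}\label{orderM}
\Delta\Big(\sum_{j\in I}\mu_j\Big)-\sum_{j\in I}\Delta(\mu_j).
\end{equation}

For $p\in\sP^g$, set
$$
\ee_p(Z)=\exp\frac{i\pi}\kappa\big((p,\tau p)+2(p,Z)\big),\qquad
\theta_p=\sum_{p'\in p+\Gamma^g}\ee_{p'} .
$$
The $\theta_p$, for $p\in\Pi=(\sP/\Gamma)^g$, form a basis of the entire functions $\theta$ such that
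\begin{equation}\label{theta}
\theta(Z+\mu)=\theta(Z),\qquad\ee_\mu(Z)\theta(Z+\tau\mu)=\theta(Z)\qquad(\mu\in\Gamma^g).
\end{equation}
These are the sections of a line bundle on $J=\HH^g/(\Gamma^g+\tau\Gamma^g)$.

Let $\mu\in\sP^g$ have $\mu_j$ in place $a$ and zero elsewhere. When $w_j$ goes around $A_a$, resp.\ $B_a$, the rules for $E$ and (\ref{neutral}) give
\begin{equation}\label{monodromy}
(Z,M)\mapsto(Z+\mu,\ \zeta M),\quad\text{resp.}\quad(Z,M)\mapsto(Z+\tau\mu,\ \zeta\,\ee_\mu(Z)M).
\end{equation}
Here $\zeta$ is a root of unity whose order is bounded in terms of $\G$ and $k$. If $w_j=y_l$, then $\zeta=1$. Indeed, all the exponents involved are then integers, and those of the prime forms add up to the even number $-\kappa(\gamma_l,\gamma_l)$.

\subsection{The forms $\Omega_p(\psi)$}

Call $u=\otimes u_j$ \emph{admissible} if each $u_j$ is $\HH$-primary of weight $\mu_j$, and the vector at $y_l$ is $\ve_{\gamma_l}$. The tensor $u_0$ is admissible. The operators $Q_0,G_n,L'_n$, acting at a point other than the $y_l$, preserve admissibility.

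\begin{lemma}\label{lem:theta}
For $u$ admissible, there is a unique expansion
$$
\langle u\rangle=M\sum_{p\in\Pi}\theta_p(Z)\Psi_p(u)
$$
in which the $\Psi_p(u)$ are independent of $y$.
\end{lemma}

{\em Proof.} Consider $\langle u\rangle/M$ as a function of $y$ on the universal cover. By Lemma \ref{lem:lattice} it has no pole along $y_l=w_j$, so it is holomorphic. It is symmetric in the $y_l$ with equal $\gamma_l$. By (\ref{monodromy}) it has the multipliers (\ref{theta}).

It is therefore a section of the pull-back of our line bundle under $Z:\prod_\gamma\on{Sym}^{r_\gamma}X\to J$, where $r_\gamma\geq g$ is the multiplicity of the simple coroot $\gamma$ in $d$. This map is a product of Abel-Jacobi maps, so it is surjective with connected fibers. Hence the section comes from $J$. \hfill\qed\medskip

We set
$$
\Omega_p(\psi)=\Psi_p(u_0)\,dz_1\wedge\cdots\wedge dz_N .
$$
This does not depend on the coordinates at the $z_j$, because $\Delta(\beta_j)=0$.

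Near any $z^0\in X^N$, we can choose $|\Pi|$ values of $y$, avoiding $z^0$ and the fixed points, for which the matrix $(\theta_p(Z))$ is invertible. Thus:

\medskip
$(*)$ \emph{Locally on $X^N$, $\Psi_p(u)$ is a linear combination, with holomorphic coefficients, of values of $\langle u\rangle/M$ at fixed $y$.}
\medskip

Let $U\subset X^N$ be the set of $z$ whose entries are distinct from each other and from the fixed points. By (\ref{monodromy}), continuation along a loop of $U$ permutes the $M\theta_p(Z)$ and multiplies them by roots of unity of bounded order. So all the $\Psi_p(u)$ are single-valued and holomorphic on a connected finite cover $Y$ of $U$. The variety $Y$ is smooth and quasi-projective. The density $\sum_p|\Omega_p(\psi)|^2$ is defined on $U$.

\subsection{Square-integrability}

\begin{prop}\label{prop:L2}
The forms $\Omega_p(\psi)$ are square-integrable on $Y$.
\end{prop}

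{\em Proof.} Blow up in $X^N$, by increasing dimension, the loci where a set $I$ of the $z_j$ coincide with a fixed point ($|I|\geq1$) or with each other ($|I|\geq2$). The complement of $U$ becomes a divisor with normal crossings, with one component for each locus (\cite{DP}).

Define the \emph{logarithmic order} of a top form along a component as its order plus $1$. For $f\,dz_1\cdots dz_N$, it equals the order of $f$ along the locus plus the codimension of the locus. By $(*)$, it is enough to show that this number is positive for $f=F_\psi/M$.

Consider a collision at a fixed point, which carries a harmonic vector $u$ of weight $\mu_0$. Set $\mu=\mu_0+\sum_I\beta_j$. In $\prod_I\hat e_{\beta_j}(z_j)u$, the coefficient of a monomial of total degree $e$ has degree $e+|I|+\Delta(\mu_0)$. By Lemma \ref{lem:gap}, it vanishes unless $e+|I|>\Delta(\mu)-\Delta(\mu_0)$. The right side is the order (\ref{orderM}) of $M$, and $|I|$ is the codimension. This is the required inequality.

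For a collision at any other point, take for $u$ the vacuum. The Lemma now gives $e+|I|-1>\Delta(\mu)$. Here $\Delta(\mu)$ is the order of $M$ and $|I|-1$ is the codimension. \hfill\qed\medskip

Let $N_\beta$ be the multiplicity of the simple root $\beta$ among the $\beta_j$. We define a Hermitian form on $\cB$ by
\begin{equation}\label{norm}
\|\psi\|^2=\frac1{\prod_\beta N_\beta!}\int_U\sum_{p\in\Pi}|\Omega_p(\psi)|^2 .
\end{equation}

\section{Integral formulas for flat sections}

Consider a holomorphic family of data $(X,P_i,t_i,x_j)$. Let $S$ be a small enough polydisc around any point of its base, and make the choices of the previous sections holomorphically over $S$. The varieties $Y$ form a topologically trivial family, so the spaces $H^N(Y,\CC)$ carry the Gauss-Manin connection.

\begin{thm}\label{thm:main}
The map
$$
\cB\to H^N(Y,\CC)^\Pi,\qquad\psi\mapsto([\Omega_p(\psi)])_{p\in\Pi},
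$$
is injective at every point of $S$. It is horizontal for a flat representative $\nabla$ of the KZB connection. Moreover:

1) For any flat family $C=(C_p)$ of classes in $H_N(Y,\CC)$, the linear form
$$
I_C(\psi)=\sum_{p\in\Pi}\int_{C_p}\Omega_p(\psi)
$$
is a flat section of $\cB^*$. Every flat section of $\cB^*$ is of this form.

2) The form (\ref{norm}) is positive definite and is preserved by $\nabla$.

3) The flat sections of $\cB$ are the sections $\sum_i\overline{I_C(\psi_i)}\,\psi_i$, where $(\psi_i)$ is any orthonormal frame.
\end{thm}

The proof has three steps. We first show that passing from $\langle u\rangle$ to $\Psi_p(u)$ replaces $T$ by $T'$ in the differential equations. We then show that $T'$ produces exact forms, and finally we apply Hodge theory.

\subsection{Elimination of the Cartan currents}

Set
$$
\chi(t)=\sum_j\mu_j\,d_t\ln E(t,w_j)-\rho\,d_t\ln\varsigma(t),\qquad
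H_h(t)=\hat h(t)dt-(h,\chi(t)).
$$
By (\ref{neutral}), $(h,\chi)$ is single-valued and obeys the rule (\ref{anomaly}). So $H_h$ is a one-form. If the factors of $u$ have weights $\mu_j$, the correlation functions of $u$ with several $H_h$ have no residues in the arguments of the $H_h$. We may therefore define a formal series in $\la\in\HH^g$ by
$$
\Phi_u(\la)=\langle e^{A(\la)}u\rangle,\qquad A(\la)=\sum_a\oint_{A_a}H_{\la_a}.
$$

Assume that the factors of $u$ are $\HH$-primary. The only poles are then the double poles of $H_h(t)H_{h'}(t')$ at $t=t'$. They disappear when $t'$ is integrated along a cycle. A holomorphic one-form is determined by its $A$-periods, and $d_td_{t'}\ln E$ has zero $A$-periods. So, with $\pa_h(t)=\sum_a\omega_a(t)(h,\pa/\pa\la_a)$, we have
\begin{equation}\label{ward}
\begin{split}
\langle H_h(t)e^{A(\la)}u\rangle&=\pa_h(t)\Phi_u,\\
\langle H_h(t)H_{h'}(t')e^{A(\la)}u\rangle&=\big(\pa_h(t)\pa_{h'}(t')+\kappa(h,h')\,d_td_{t'}\ln E(t,t')\big)\Phi_u .
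\end{split}
\end{equation}

\begin{lemma}\label{lem:points}
For $u$ admissible, we have
\begin{equation}\label{fourier}
\Phi_u(\la)=M\sum_{p\in\Pi}\theta_p(Z+\kappa\la)\Psi_p(u).
\end{equation}
If $w_j$ is one of the points $z_l$, then
\begin{equation}\label{translate}
\pa_{w_j}\Psi_p(u)=\Psi_p(L'^{(j)}_{-1}u).
\end{equation}
This also holds for $w_j=P_i$, if $P_i$ moves on a fixed curve and $\psi$ is flat in this direction.
\end{lemma}

{\em Proof.} We have $L_{-1}^\HH u_j=\kappa^{-1}(\hat\mu_j)_{-1}u_j$. The constant term of $\kappa^{-1}(\mu_j,\chi(t))$ at $t=w_j$ is $\pa_{w_j}\ln M$. Take the constant term at $t=w_j$ in the first line of (\ref{ward}), and use $\pa_{w_j}\Phi_u=\Phi_{L_{-1}^{(j)}u}$. We get
\begin{equation}\label{dw}
\big(\pa_{w_j}-\kappa^{-1}\pa_{\mu_j}(w_j)\big)(\Phi_u/M)=\Phi_{L'^{(j)}_{-1}u}/M .
\end{equation}
The operator on the left kills $\theta_p(Z+\kappa\la)$. For $w_j=y_l$ the right side vanishes, by Lemma \ref{lem:lattice}.

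After division by $M$, the two sides of (\ref{fourier}) thus satisfy the same equations in $y$, and they agree at $\la=0$. For generic $y$, the operators $\pa_{\gamma_l}(y_l)$ span all first derivatives in $\la$. So (\ref{fourier}) follows by induction on the degree in $\la$. Substituting it in (\ref{dw}) gives (\ref{translate}). \hfill\qed\medskip

We now deform the curve, in the notation of sect.\ \ref{sect:blocks}, (c). We transport the points $y_l,z_j$ and the charts around them by the flow of $\tilde\pa$. Then $T[\xi]$ acts only at the fixed points.

\begin{lemma}\label{lem:moduli}
There is a holomorphic function $W$ on $S$ such that, for all $\Psi$, all $p$ and all admissible $u$,
\begin{equation}\label{deform}
(D\Psi)_p(u)=\pa\Psi_p(u)+\Psi_p(T'[\xi]u)+W\,\Psi_p(u).
\end{equation}
\end{lemma}

{\em Proof.} We work near one value of $(y,z)$; the identity then extends by analytic continuation. Choose a coordinate on an annulus around each $A_a$, and transport it by $\tilde\pa$. In these coordinates the periods of $\chi$ belong to $i\pi\sP$, so they are constant. As $D$ commutes with propagation, we get
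$$
\Phi^{D\Psi}_u=\pa\Phi_u+\Phi_{T'[\xi]u}+\Phi_{T^\HH[\xi]u}.
$$
The vector $T^\HH[\xi]u$ is obtained from $u$ by a polynomial of degree $\leq2$ in the $\hat h_{-n}$, $n>0$, which depends only on $\xi$ and the weights. Expanding (\ref{ward}) at the fixed points, we find $\Phi_{T^\HH[\xi]u}=\cP(\pa/\pa\la)\Phi_u$. Here $\cP$ is a polynomial whose coefficients are independent of $\la$, $u$ and $\Psi$.

Now substitute (\ref{fourier}) and compare the coefficients of $e^{2i\pi(p,\la)}$, for $p\in\sP^g$. We obtain (\ref{deform}) with
$$
W=\pa\ln(M\ee_p(Z))+\cP(2i\pi p).
$$
It remains to see that $W$ is independent of $p$, $y$ and $z$. We may assume that some $\Psi_{p_0}(u)$ is not identically zero.

In (\ref{deform}), everything except $W$ is independent of $y$ and is $\Gamma^g$-periodic in $p$. So $W$ is constant on $p_0+\Gamma^g$. Being polynomial in $p$, it is independent of $p$, and then also of $y$.

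Finally, apply $\pa_{z_j}$ to (\ref{deform}), and subtract the same equation written for $L'^{(z_j)}_{-1}u$. The operator $L'^{(z_j)}_{-1}$ commutes with $T'[\xi]$, since they act at different points. By (\ref{translate}), what remains is $(\pa_{z_j}W)\Psi_p(u)=0$. \hfill\qed\medskip

\subsection{Exact forms}

\begin{lemma}\label{lem:exact}
If $L'_n$ acts at a fixed point, the form $\Psi_p(L'_nu_0)\,dz_1\wedge\cdots\wedge dz_N$ is exact on $Y$.
\end{lemma}

{\em Proof.} Let $u^{[j]}$ be obtained from $u_0$ by replacing $\hat e_{\beta_j}$ by $c_{\beta_j}$. The factors of $u_0$ at the $P_i,x_j,y_l$ are harmonic. So (\ref{Qe}) gives $Q_0u_0=\kappa\sum_j\pm L'^{(z_j)}_{-1}u^{[j]}$. We have $\kappa L'_n=Q_0G_n+G_nQ_0$, and $\Psi_p(Q_0G_nu_0)=0$ by (\ref{Qward}). Using (\ref{translate}), we find
$$
\Psi_p(L'_nu_0)=\sum_j\pm\,\pa_{z_j}\Psi_p(G_nu^{[j]}).
$$
Now $\Psi_p(G_nu^{[j]})$ is a function in $z_j$ and a one-form in each other $z_l$. It therefore defines a holomorphic $(N-1)$-form on $Y$. \hfill\qed\medskip

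\subsection{Proof of Thm.\ \ref{thm:main}}

The Gauss-Manin derivative is induced by the Lie derivative along $\tilde\pa$. Apply Lemma \ref{lem:moduli} to $u_0$, and use Lemma \ref{lem:exact} and $D(\psi\otimes\phi)=(D\psi+f\psi)\otimes\phi$. We get
$$
\pa[\Omega_p(\psi)]=[\Omega_p(\nabla_\pa\psi)],\qquad\nabla_\pa=D+f-W .
$$
So our map is horizontal.

Let $\bar Y$ be a smooth projective compactification of $Y$, with boundary divisor $\pa Y$. By Prop.\ \ref{prop:L2}, $\Omega_p(\psi)$ extends to a holomorphic $N$-form on $\bar Y$. Its class lies in the step $F^N$ of the Hodge filtration. Since $\dim\pa Y<N$, we have $F^NH^N(\pa Y)=0$ (\cite{De}, 8.2.4). Hence the class comes from $H^N_c(Y)$.

It follows that $\int_Y\Omega_p(\psi)\wedge\overline{\Omega_p(\psi')}$ is the value, on the two classes, of the intersection form on the image of $H^N_c(Y)\to H^N(Y)$. This form is topological. So (\ref{norm}) is preserved by $\nabla$. Moreover, $[\Omega_p(\psi)]=0$ implies $\Omega_p(\psi)=0$.

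By Prop.\ \ref{prop:inj}, our map is thus injective when the $x_j$ are generic. Enlarge $S$ so that the $x_j$ move freely. A horizontal map has constant rank, so it is injective everywhere. Therefore $\nabla$ is flat and (\ref{norm}) is positive definite, which proves 2).

The transpose $H_N(Y,\CC)^\Pi\to\cB^*$ is horizontal and surjective, which proves 1). The section in 3) is the vector which represents $I_C$ for the invariant scalar product, so 3) follows from 1) and 2). \hfill\qed\medskip

\section{The scalar product}\label{sect:scalar}

\subsection{Modular invariance}

\begin{prop}\label{prop:modular}
Up to a positive factor, (\ref{norm}) is independent of the homology basis, of $\eta$, of the lifts, of $\phi$ and of the positions of the $x_j$. In particular, it is invariant up to a factor under the monodromy of the KZB connection.
\end{prop}

{\em Proof.} Set
$$
\cM=|M|^2\exp\frac{2\pi}\kappa\big(\Imm Z,(\Imm\tau)^{-1}\Imm Z\big).
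$$
By (\ref{monodromy}), this density is single-valued in $(y,z)$. Its singularities are fixed by the weights. Away from them, $\pa\bar\pa\ln\cM$ is expressed through $\sum(\Imm\tau)^{-1}_{ab}\,\omega_a\otimes\bar\omega_b$, which is intrinsic. So for two sets of choices, the ratio of the densities $\cM$ has a pluriharmonic logarithm on $X^{r+N}$, and is constant.

Now $|F_\psi|^2/\cM$ depends on $y$ only through its image in $\prod_\gamma\on{Pic}^{r_\gamma}(X)\simeq J$. The orthogonality relations of theta-functions give, for the invariant measure,
\begin{equation}\label{intrinsic}
\int_J|F_\psi|^2/\cM=c(\tau)\sum_p|\Omega_p(\psi)|^2,\qquad c(\tau)>0.
\end{equation}
This proves independence of all choices except the $x_j$. When only the $x_j$ move, the projective connection is trivial, and we apply Thm.\ \ref{thm:main}, 2). \hfill\qed\medskip

\begin{cor}\label{cor:geom}
Let $S$ be a smooth connected variety carrying an algebraic family $(X,P_i,x_j)$, and let $\cU\to S$ be the family of the spaces $U$. The flat bundle $\on{End}(\cB)$ embeds in $R^{2N}\pi_*\CC$, where $\pi$ is the projection to $S$ of a finite \'etale cover of $\cU\times_S\cU$.
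\end{cor}

{\em Proof.} By the proof of Lemma \ref{lem:theta}, the $M\theta_p(Z)$ span the space of symmetric multidifferentials in $y$ whose orders at the collisions are at least those of $M$. These spaces form a vector bundle on $\cU$. Over a small open subset of $S$, each set of choices gives it a frame $(M\theta_p)$, and hence defines a unitary local system $\cH$ with finite monodromy.

Formula (\ref{intrinsic}) holds for any vector of this bundle. So the holomorphic matrix $R$ relating two frames is such that $R^*R$ is a scalar function on $S$. Therefore $R$ is the product of a function on $S$ and a constant unitary matrix. This matrix normalizes the theta group, which is finite modulo scalars and acts irreducibly, by the same matrices in each frame. So it takes finitely many values modulo scalars.

The scalars cancel in $\cH\boxtimes\bar\cH$. These local systems therefore glue to a local system with finite monodromy on $\cU\times_S\cU$. By Thm.\ \ref{thm:main},
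$$
(\,\cdot\,,\psi')\,\psi\mapsto[\Omega(\psi)]\otimes\overline{[\Omega(\psi')]}
$$
is a flat embedding of $\on{End}(\cB)$ in its fiberwise cohomology, independent of the choices. Finally, a local system with finite monodromy is a summand of the direct image of $\CC$ from a finite cover. \hfill\qed\medskip

\subsection{Fusion and comparison with the Reshetikhin-Turaev theory}

We now fix $X$, the $x_j$ and the other choices, and let $n$ and the $(P_i,t_i,\La_i)$ vary. On a fixed curve the KZB connection is a true flat connection.

Let $\cI^\La_{\La'\La''}$ be the space of intertwining operators from $\VV_{\La'}\otimes\VV_{\La''}$ to $\VV_\La$. Let $\psi$ be a block with $\VV_\La$ at a point $P$, with coordinate $t$. For $\cY\in\cI^\La_{\La'\La''}$, the series
$$
\psi_q(u'\otimes u''\otimes\cdots)=\psi(\cY(u',q)u''\otimes\cdots)
$$
converges for small $q\neq0$ to a flat family of blocks, with $\VV_{\La'}$ at $t=q$ and $\VV_{\La''}$ at $t=0$. This construction commutes with propagation and gives an isomorphism
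\begin{equation}\label{fusion}
\bigoplus_\La\cI^\La_{\La'\La''}\otimes\cB(\La,\ldots)\simeq\cB(\La',\La'',\ldots)
\end{equation}
(\cite{TUY,Gui}).

Call a family of scalar products on the spaces $\cB$ of $X$ \emph{factorizable} if it has two properties:

(i) it is invariant under parallel transport, renumbering of the points and insertion of the vacuum module;

(ii) for some scalar products on the $\cI^\La_{\La'\La''}$, all the maps (\ref{fusion}) are unitary.

\medskip
The integrable modules of level $k$ form a modular fusion category $\cC$, and the modular functor of conformal blocks is isomorphic to the Reshetikhin-Turaev functor of $\cC$ (\cite{BK,DW}). For any unitary structure on $\cC$, the scalar products of this theory (\cite{Tu}, chap.\ IV) are factorizable.

\begin{thm}\label{thm:tqft}
1) The scalar products (\ref{norm}) are factorizable.

2) Two factorizable families are proportional on each space $\cB$.

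Hence (\ref{norm}) is a positive multiple of the Reshetikhin-Turaev scalar product, for any unitary structure on $\cC$.
\end{thm}

{\em Proof.} Let us prove 1). Renumbering and insertion of the vacuum do not change the integral. Neither does a change of $t_i$, because $F_\psi$ and $M$ are differentials of the same order at $P_i$. When $P_i$ moves and $\psi$ is flat, the classes $[\Omega_p(\psi)]$ are constant, by (\ref{translate}) and Lemma \ref{lem:exact}. So the scalar product is parallel; in particular it extends across $P_i=x_j$. This proves (i).

To prove (ii), we compute the limit of the scalar product as $q\to0$. Blow up $X^N\times\{|q|<q_0\}$ as in Prop.\ \ref{prop:L2}, treating $q$ as one more moving point. Along the boundary components which map onto the $q$-disc, $\Omega_p(\psi_q)\wedge dq/q$ has positive logarithmic order, by the proof of that Proposition. The fiber $q=0$ is reduced. It has one component $D_I$ for each subset $I\subset\{1,\ldots,N\}$, where $q$ and the $z_j$, $j\in I$, tend to $P$. Two of these components meet only if the subsets are nested.

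The expansion of $F_{\psi_q}$ along $D_I$ is obtained by placing at $P$ the series
$$
\prod_{j\in I}\hat e_{\beta_j}(z_j)\,\big(\cY(v_{\La'},q)v_{\La''}\otimes\vac\big).
$$
Its coefficients lie in $\VV_\La\otimes\FF_+$ and have weight $\mu=\sum_I\beta_j-\La'-\La''$. The count of Prop.\ \ref{prop:L2} shows that a coefficient of degree $\delta$ contributes in logarithmic order $\delta-\Delta(\mu)$. By Lemmas \ref{lem:laplace} and \ref{lem:unique}, this order is positive unless $\mu=-\La$ and the coefficient is a multiple of $v_\La\otimes\vac$, in which case it is zero.

Call $I$ \emph{critical} if $\mu=-\La$. Distinct critical sets are not nested. For $I$ critical, put $z_j=q\zeta_j$ for $j\in I$. The residue along $D_I$ is then $\Omega^0(\cY)\wedge\Omega_p(\psi)$, up to a root of unity, where
\begin{multline*}
\Omega^0(\cY)=\Big\langle v_\La^*,\prod_{j\in I}e_{\beta_j}(\zeta_j)\,\cY(v_{\La'},1)v_{\La''}\Big\rangle
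\prod_{j<l}(\zeta_j-\zeta_l)^{-(\beta_j,\beta_l)/\kappa}\\
\cdot\prod_j(\zeta_j-1)^{(\beta_j,\La')/\kappa}\,\zeta_j^{(\beta_j,\La'')/\kappa}\,d\zeta_j .
\end{multline*}

Take a second triple $(\tilde\La,\tilde\cY,\tilde\psi)$. Near a point of the fiber $q=0$, choose coordinates $s_0,\ldots,s_N$ adapted to the boundary, with $q=s_0\cdots s_b$. The integrand of $(\psi_q,\tilde\psi_q)$ has the form
$$
\varphi(s)\prod_{i\geq0}|s_i|^{2a_i}\prod_{i\geq1}|ds_i/s_i|^2,
$$
with $\varphi$ bounded, and continuous if $\La=\tilde\La$. All $a_i$ are positive, except on a component which is critical for both $\La$ and $\tilde\La$. There is at most one such component in the chart, and we take it to be $s_0=0$.

Use $s_1,\ldots,s_N$ as coordinates on the fibers. Dominated convergence shows that the limit of the integral is the sum of the integrals of the residues over these components. The limit is therefore zero if $\La\neq\tilde\La$.

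If $\La=\tilde\La$, write $\La'+\La''-\La=\sum n_\beta\beta$. There are $\prod_\beta\binom{N_\beta}{n_\beta}$ critical sets, with equal contributions. Since the scalar product does not depend on $q$, we get
$$
(\psi_q,\tilde\psi_q)=(\cY,\tilde\cY)\,(\psi,\tilde\psi),\qquad
\|\cY\|^2=\frac1{\prod_\beta n_\beta!}\int|\Omega^0(\cY)|^2 .
$$
This proves (ii).

Let us prove 2). Let $\Theta$ be the operator which compares the two scalar products on each $\cB$, and let $\vartheta$ be the analogous operator on each $\cI^\La_{\La'\La''}$. They are diagonalizable, with positive eigenvalues. The operator $\Theta$ is parallel, and it corresponds to $\oplus\,\vartheta\otimes\Theta$ under (\ref{fusion}).

View $\vartheta$ as a natural automorphism of the tensor product of $\cC$. Fusing three points in the two possible orders gives $\vartheta_{1,2}\vartheta_{12,3}=\vartheta_{2,3}\vartheta_{1,23}$, and the factors on each side commute. So $\ln\vartheta$ is a Davydov-Yetter $2$-cocycle. This cohomology vanishes in positive degrees for a fusion category (\cite{ENO}, Thm.\ 2.27). Hence $\ln\vartheta$ acts on $\cI^\La_{\La'\La''}$ as a scalar $a(\La')+a(\La'')-a(\La)$. Compatibility with the vacuum gives $a(0)=0$.

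The operators $\Theta'=e^{-\sum a(\La_i)}\Theta$ therefore commute with parallel transport, with insertion of the vacuum, and with the inclusions and projections defined by (\ref{fusion}).

In the Reshetikhin-Turaev description, $\cB$ is spanned by the $\cC$-colored ribbon graphs in a handlebody bounded by $X$, which end at the $P_i$. Graphs in $X\times[0,1]$ act by stacking. This action is generated by the operations just listed, so it commutes with $\Theta'$.

When there are no marked points, consider the link formed by $g$ meridians with the Kirby color. By modularity, it acts as a nonzero multiple of a projector onto the line of the empty graph. So the empty graph is an eigenvector of $\Theta'$. Every graph can be pushed into a collar of $X$, and is thus obtained from the empty graph by stacking. Hence $\Theta'$ is scalar. \hfill\qed\medskip

\subsection{The case of $\SL_2$}

For $\G=\SL_2$ we have $\hat e=e$. There are $g$ points $y_l$ and $g+1$ points $x_j$, and $N=kg+\frac12\sum_i\La_i$. The function $F_\psi$ is the product of
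$$
\psi\Big(\bigotimes_iv_{\La_i}\otimes\prod_{l=1}^g\ve'_{\al}(y_l)\prod_{j=1}^Ne(z_j)\Big)
$$
and a fermionic factor independent of $z$. The first factor is a correlation function of the kind used in \cite{EF}, twisted by the line bundle $\cO(\sum y_l)$. By the bosonization formula of \cite{VV}, the second is a product of prime forms and powers of $\varsigma$ with Riemann's theta-function of the degree $g-1$ divisor $2\sum y_l-\sum x_j$. This theta-function plays the role of the one which occurs in the denominator of the solutions of \cite{EF}.

\begin{thebibliography}{KNTY}

\bibitem[A]{A} J.E. Andersen, {\it Mapping class group invariant unitarity of the Hitchin connection over Teichm\"uller space}, arXiv:1206.2635.

\bibitem[BK]{BK} B. Bakalov, A. Kirillov, {\it Lectures on tensor categories and modular functors}, AMS, 2001.

\bibitem[Be]{Be} P. Belkale, {\it Unitarity of the KZ/Hitchin connection on conformal blocks in genus $0$ for arbitrary Lie algebras}, J. Math. Pures Appl. 98 (2012).

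\bibitem[BFS]{BFS} R. Bezrukavnikov, M. Finkelberg, V. Schechtman, {\it Factorizable sheaves and quantum groups}, Lecture Notes in Math. 1691, 1998.

\bibitem[BL]{BL} A. Boer, E. Looijenga, {\it On the unitary nature of abelian conformal blocks}, arXiv:0711.0895.

\bibitem[DW]{DW} C. Damiolini, L. Woike, {\it Modular functors from conformal blocks of rational vertex operator algebras}, arXiv:2507.05845.

\bibitem[DP]{DP} C. De Concini, C. Procesi, {\it Wonderful models of subspace arrangements}, Selecta Math. 1 (1995).

\bibitem[De]{De} P. Deligne, {\it Th\'eorie de Hodge III}, Publ. Math. IHES 44 (1974).

\bibitem[DVV]{DVV} R. Dijkgraaf, E. Verlinde, H. Verlinde, {\it Topological strings in $d<1$}, Nucl. Phys. B352 (1991).

\bibitem[EF]{EF} B. Enriquez, G. Felder, {\it Solutions of the KZB equations in genus greater than one}, arXiv:math/9912198.

\bibitem[ENO]{ENO} P. Etingof, D. Nikshych, V. Ostrik, {\it On fusion categories}, Ann. of Math. 162 (2005).

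\bibitem[FG]{FG} F. Falceto, K. Gaw\c edzki, {\it Unitarity of the Knizhnik-Zamolodchikov-Bernard connection and the Bethe Ansatz for the elliptic Hitchin systems}, arXiv:hep-th/9604094.

\bibitem[Fay]{Fay} J. Fay, {\it Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, 1973.

\bibitem[FS]{FS} B. Feigin, A. Stoyanovsky, {\it A realization of the modular functor in the space of differentials and the geometric approximation of the moduli space of $G$-bundles}, Funct. Anal. Appl. 28 (1994).

\bibitem[FV]{FV} G. Felder, A. Varchenko, {\it Integral representation of solutions of the elliptic Knizhnik-Zamolodchikov-Bernard equations}, Int. Math. Res. Notices (1995), no.\ 5.

\bibitem[FB]{FB} E. Frenkel, D. Ben-Zvi, {\it Vertex algebras and algebraic curves}, 2nd ed., AMS, 2004.

\bibitem[Ga]{Ga} K. Gaw\c edzki, {\it $SU(2)$ WZW theory at higher genera}, arXiv:hep-th/9402091.

\bibitem[Ge]{Ge} E. Getzler, {\it Manin triples and $N=2$ superconformal field theory}, arXiv:hep-th/9307041.

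\bibitem[Go]{Go} P. Godfard, {\it Hodge structures on conformal blocks}, arXiv:2406.07459.

\bibitem[Gui]{Gui} B. Gui, {\it Sewing and propagation of conformal blocks}, arXiv:2110.04774; {\it Conformal blocks: vector bundle structures, sewing, and factorization}, arXiv:2605.17020.

\bibitem[HT]{HT} S. Hosono, A. Tsuchiya, {\it Lie algebra cohomology and $N=2$ SCFT based on the GKO construction}, Comm. Math. Phys. 136 (1991), 451--486.

\bibitem[KNTY]{KNTY} N. Kawamoto, Y. Namikawa, A. Tsuchiya, Y. Yamada, {\it Geometric realization of conformal field theory on Riemann surfaces}, Comm. Math. Phys. 116 (1988).

\bibitem[KS]{KS} Y. Kazama, H. Suzuki, {\it New $N=2$ superconformal field theories and superstring compactification}, Nucl. Phys. B321 (1989).

\bibitem[KT]{KT} G. Kuroki, T. Takebe, {\it Bosonization and integral representation of solutions of the Knizhnik-Zamolodchikov-Bernard equations}, arXiv:math/9809157.

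\bibitem[R]{R} T.R. Ramadas, {\it The ``Harder-Narasimhan trace'' and unitarity of the KZ/Hitchin connection: genus $0$}, Ann. of Math. 169 (2009).

\bibitem[SV]{SV} V. Schechtman, A. Varchenko, {\it Arrangements of hyperplanes and Lie algebra homology}, Invent. Math. 106 (1991).

\bibitem[TUY]{TUY} A. Tsuchiya, K. Ueno, Y. Yamada, {\it Conformal field theory on universal family of stable curves with gauge symmetries}, Adv. Stud. Pure Math. 19 (1989).

\bibitem[Tu]{Tu} V. Turaev, {\it Quantum invariants of knots and $3$-manifolds}, de Gruyter, 1994.

\bibitem[VV]{VV} E. Verlinde, H. Verlinde, {\it Chiral bosonization, determinants and the string partition function}, Nucl. Phys. B288 (1987).

\end{thebibliography}

\end{document}
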